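\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\cV}{\mathcal V}\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}\newcommand{\cC}{\mathcal C}\newcommand{\fT}{\mathfrak T}
\newcommand{\oX}{\overline X}\newcommand{\oS}{\overline S}\newcommand{\oY}{\overline Y}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\DR}{\operatorname{DR}}\newcommand{\rig}{\mathrm{rig}}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\ }
\newenvironment{stat}[1]{\head{#1.}\itshape}{\par\medskip}
\newenvironment{pf}{\noindent\textit{Proof.}\ }{\hfill$\square$\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1.}\ }

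\begin{document}

\begin{center}
\textbf{\large Direct images of isocrystals: the optimal radius of overconvergence}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent\textbf{Contents}
\begin{enumerate}
\item[0.] Introduction
\item[1.] A Newton homotopy of order $p$
\item[2.] Generalities on radii of overconvergence
\item[3.] Direct images of isocrystals
\begin{enumerate}
\item[3.1.] Tubes of fixed radius
\item[3.2.] Finiteness
\item[3.3.] Base change
\item[3.4.] The radius of the direct images
\item[3.5.] Optimality
\end{enumerate}
\end{enumerate}

\noindent\textbf{Abstract}

\smallskip
Berthelot's conjecture, now a theorem, says that the direct images of an overconvergent isocrystal under a proper smooth morphism are overconvergent. We prove a quantitative form of it, with an explicit strict neighbourhood and an explicit radius of convergence. If the isocrystal has slope at most $\beta$ along the boundary and a model of the morphism has logarithmic different at most $\delta$, then over a smooth base all the direct images have slope at most
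$\delta+\max(\beta,\delta/(p-1))$.
This bound is optimal for every $p$, in every relative dimension and every degree. It also holds over a singular base if the model is a complete intersection, and it can fail there otherwise. We assume no lifting, no projectivity and no Frobenius structure.

\smallskip
\noindent Key words: rigid cohomology, overconvergent isocrystals, direct images, radius of convergence, $p$-adic slopes, different.

\section*{0. Introduction}

Throughout, $\cV$ is a complete discrete valuation ring of mixed characteristic $(0,p)$, with residue field $k$, fraction field $K$ and uniformizer $\pi$.

Let $f:X\to S$ be a proper smooth morphism of $k$-schemes and $E$ an overconvergent isocrystal on $X/K$. The overconvergence of $R^qf_{\rig*}E$ means that it is defined on \emph{some} strict neighbourhood, and that the radius of its Taylor series tends to $1$ at the boundary at \emph{some} rate. We give an explicit neighbourhood and the best possible rate.

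Here is the simplest case. Suppose that $f$ extends to a proper morphism $\oX\to\oS$ from a smooth variety to a smooth curve. Let $t$ be a parameter at a rational boundary point, and suppose that the fibre $\sum m_iD_i$ over this point has strict normal crossings. Choose integers $\delta_i$ such that the zero scheme of the logarithmic form $f^*(dt/t)$ is contained in $\sum\delta_iD_i$. If $\beta_i$ is the largest $p$-adic slope of $E$ along $D_i$, then the largest slope of each direct image satisfies
\[
\beta(R^qf_{\rig*}E)\ \le\ \max_i\ \frac1{m_i}\Bigl(\delta_i+\max\Bigl(\beta_i,\frac{\delta_i}{p-1}\Bigr)\Bigr).\tag{0.1}
\]
The right-hand side does not involve $q$, the dimension or the rank of $E$. The general result [Theorem (3.4.2)] allows singular models and bases of any dimension. It applies to every overconvergent isocrystal.

The main tool is in \S1. It is a homotopy which contracts the tube of a scheme at the speed of a Newton method of order $p$ [Theorem (1.6)]. Suppose that the Jacobian is controlled by a function $a$. The usual quadratic method, as in Elkik's lemma [El], works in the tube of radius $|a|^2$. Ours works in the tube of radius $|a|^{p/(p-1)}$.

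In \S2 we attach radius functions to isocrystals on arbitrary pairs with divisorial boundary, and compare them with the usual slopes [Proposition (2.4)].

In \S3 we study the de Rham cohomology of closed tubes over an affinoid base. When their radius $r$ lies in an explicit interval, this cohomology is independent of $r$ [(3.1.3)] and finitely generated [(3.2.3)], and it commutes with base change [(3.3.1)]. A tube of radius $r$ does not change when the base point moves by at most $r$, and this gives the radius of the direct images. We then show that equality occurs in (0.1) for a dense set of parameters [(3.5.1)]. We also show that the one restriction in the theorem, that the base be smooth or the model a complete intersection, cannot be dropped [(3.5.2)].

Overconvergence of the direct images was conjectured by Berthelot [B 1, (4.3)]. For liftable morphisms it is due to Berthelot, Tsuzuki [Ts] and \'Etesse [Et, (3.4.4), (3.4.8.2)], whose theorem is the one refined here. \'Etesse also allows isocrystals relative to a formal scheme $\mathcal W$; we treat only $\mathcal W=\Spf\cV$. Other forms of the conjecture were proved by Shiho [Sh] and Caro [Ca]; see the survey [La]. Ertl and Vezzani [E-V] settled the case of constant coefficients. Qin [Q, Theorem 6.1.1] recently proved it for arbitrary coefficients, and reports an independent proof by D'Addezio. These statements are qualitative. We do not use them. Our argument proves overconvergence again along the way, but what is new is the radius.

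For $\delta=0$, inequality (0.1) is a $p$-adic counterpart, for proper generic fibre, of a conjecture of Leal [Le] on $\ell$-adic sheaves on semistable families, studied by Hu and Teyssier [H-T 1], [Hu]. Bounds for finite direct images of \'etale sheaves are given in [H-T 2]. The idea of reading ramification on tubes comes from Abbes and Saito [A-S]. Cohomology of tubes of fixed radius appears in [Sh], building on Ogus's enlargements [Og]. In one variable, the exponent $1/(p-1)$ is familiar from the $p$-adic Rolle theorem (see [Fa]). Two steps of \S3.2 adapt arguments of Bhatt and de Jong [B-dJ] and of Cartan, Serre and Kiehl [Ki].

\head{Notations.} Schemes over $k$ and $\pi$-adic formal $\cV$-schemes are separated and of finite type. Formal schemes need not be flat. For frames, tubes, $j^\dagger$ and overconvergent isocrystals we refer to [B 2], [LS] and [C-T]. Points of rigid spaces are taken in the sense of Berkovich. Thus affinoids are compact, and strict inequalities between continuous functions define admissible opens. For an ideal $I$, we write $|I|$ for the maximum of the absolute values of local generators. For $\rho\in(0,1]^l$ and $b\in\mathbb R^l$ we put $\rho^b=\prod\rho_i^{b_i}$ and $\langle\rho\rangle=\prod\rho_i$. Radii that define affinoids are taken in $|\pi|^{\mathbb Q}$.

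\section*{1. A Newton homotopy of order $p$}

\head{1.1.} A \emph{divisor} on a scheme or formal scheme is a line bundle with a section, which may be a zero divisor. Sums of divisors are tensor products. A \emph{log pair} $(\oX,D)$ is a $k$-scheme with divisors $D_1,\dots,D_l$. We write $X$ for the open subset where all their sections are invertible. The log pair is \emph{smooth} if $\oX$ is Zariski locally \'etale over an affine space, in such a way that the nonempty $D_i$ are the inverse images of distinct coordinate hyperplanes.

A morphism $f:(\oX,D)\to(\oS,T)$, where $T=(T_1,\dots,T_e)$, is a morphism of schemes together with isomorphisms $f^*T_j\simeq\sum_im_{ji}D_i$, with $m_{ji}\in\mathbb N$. We put $m_j=(m_{ji})_i$ and $\rho^m=(\rho^{m_j})_j$. We call $f$ \emph{vertical} if each $D_i$ occurs in some $f^*T_j$. In that case $X=f^{-1}(S)$. Any morphism of schemes $\oX\to\oS$ becomes vertical on taking $D=f^*T$.

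\head{1.2.} Let $f$ be vertical. Take an affine open $U\subset\oX$ over an affine open $\Spec A\subset\oS$, with trivializations of the line bundles of the $D_i$ on $U$ and of the $T_j$ on $\Spec A$. The sections become functions $z_i$ and $t_j$, and $t_j=u_jz^{m_j}$ for units $u_j$. A \emph{chart} consists of these data and of functions $x_1,\dots,x_n$ on $U$ such that
\[
\Lambda=A[x,z,u^{\pm1}]/(t_j-u_jz^{m_j})_j\longrightarrow\cO(U)\tag{1.2.1}
\]
is surjective. Let $I$ be the kernel and $N=n+l$. Inverting the $t_j$ in $\Lambda$ is the same as inverting the $z_i$, and gives $A[1/t][x,z^{\pm1}]$.

Let $y=(y',y'')$ be an $N$-tuple in a $\Lambda$-algebra, with the $1+y''_i$ invertible. \emph{Translation by $y$} is the $A$-homomorphism $F\mapsto F^y$ defined on $\Lambda$ by
\[
x\mapsto x+y',\qquad z_i\mapsto z_i(1+y''_i),\qquad u_j\mapsto u_j\prod_i(1+y''_i)^{-m_{ji}}.
\]
Differentiating at $y=0$ gives $A$-derivations $\partial_1,\dots,\partial_N$ of $\Lambda$. They define a linear map $d:I/I^2\to\cO(U)^N$.

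\begin{stat}{Definition (1.3)}
An element $\delta\in\mathbb N^l$ is a \emph{different} for $f$ if $\oX$ is covered by charts admitting a linear map $\psi:\cO(U)^N\to I/I^2$ with $\psi\circ d=z^\delta$. If in each of these charts $I$ is also generated by elements which form a basis of $I/I^2$, we call $f$ a \emph{complete intersection} with different $\delta$.
\end{stat}

Equivalently, there is a derivation $\theta=\sum\theta_\nu\partial_\nu$, with $\theta_\nu\in I$, such that
\[
\theta F\equiv z^\delta F\pmod{I^2}\qquad\text{for all }F\in I.\tag{1.3.1}
\]
This is a logarithmic form of the condition that $z^\delta$ kill $\mathrm{Ext}^1$ of the cotangent complex; compare [G-R, 5.4]. Adding a redundant variable $x_{n+1}$ adds an isomorphism as a direct summand of $d$, and preserves both conditions of (1.3). So we may assume when convenient that the $x_\nu$ generate $\cO(U)$ over $k$.

\begin{stat}{Proposition (1.4)}
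Let $f$ be vertical.
\begin{enumerate}
\item[(1)] If $X\to S$ is smooth, then $f$ has a different.
\item[(2)] Suppose that both log pairs are smooth, and that $z^\delta$ kills the cokernel of the map of logarithmic tangent sheaves $\mathcal T_{\oX}(-\log D)\to f^*\mathcal T_{\oS}(-\log T)$. Then $f$ is a complete intersection with different $\delta$.
\end{enumerate}
\end{stat}

\begin{pf}
\textbf{For (1).} By the Jacobian criterion, $d$ becomes split injective once the $z_i$ are inverted. Clear denominators in a splitting, on finitely many charts.

\textbf{For (2).} The morphism $(t_j/u_j)_j:\Spec A\times\mathbb G_m^e\to\mathbb A^e$ is smooth, and $\Spec\Lambda\to\mathbb A^{n+l}$ is a base change of it. Hence $\Spec\Lambda$, with the divisors of the $z_i$, is a smooth log pair. Let $\Omega$ be the restriction to $U$ of its sheaf of logarithmic differentials. We have exact sequences of vector bundles
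\[
0\to I/I^2\to\Omega\to\Omega^1_U(\log D)\to0,\qquad
0\to f^*\Omega^1_{\oS}(\log T)\to\Omega\to\cO_U^N\to0 .
\]
The cokernel of the dual of $d$ and the cokernel in the statement are both the quotient of $\Omega^\vee$ by $\mathcal T_U(-\log D)+\cO_U^N$. Since $I/I^2$ is projective, $\psi$ exists in every chart.

Near a point of $U$, the ideal $I$ is generated by a basis of $I/I^2$ after inverting some $g\in\Lambda$. Adding a variable $x_{n+1}$ and the equation $gx_{n+1}=1$ gives a chart of the required kind.
\end{pf}

The next lemma is the source of the exponent $p$. The idea is to truncate at order $p$ the flow $(1-\tau)^\eta$ of an approximate Euler vector field $\eta$.

\begin{stat}{Lemma (1.5)}
Define $\Lambda$ by the presentation in (1.2.1), over any $\mathbb Z_{(p)}$-algebra $A$ with elements $t_j$. Let $O$ be a $\Lambda$-algebra in which the $z_i$ are invertible, $\Lambda'\subset O$ a $\Lambda$-subalgebra, and $J$ an ideal of $\Lambda'$. Let $\eta$ be an $A$-derivation of $O$ such that
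\[
\eta\Lambda'\subset J,\qquad(\eta-1)J\subset J^2,\qquad\eta z_i\in z_iJ .
\]
Put $a=z^\delta$. Then there is $y\in(\tau J[\tau])^N$ with the following property. For every $F\in\Lambda$ whose image lies in $aJ$, the element $F^y$ lies in the ideal of $\Lambda'[\tau][\prod(1+y''_i)^{-1}]$ generated by $(1-\tau)aJ$ and $J^p$.
\end{stat}

\begin{pf}
Let $w$ be a monomial in the $z_i$. Then $\eta w\in wJ$, so the Leibniz rule gives
\[
(\eta-\nu)(wJ^\nu)\subset wJ^{\nu+1}\qquad(\nu\ge0).\tag{1.5.1}
\]
For $0\le\nu<p$ put $\eta_\nu=\eta(\eta-1)\cdots(\eta-\nu+1)/\nu!$, and set
\[
\Theta=\sum_{\nu=0}^{p-1}(-\tau)^\nu\eta_\nu .
\]
By (1.5.1), $\eta_\nu(w\Lambda')\subset wJ^\nu$. Also $\eta_\nu(bc)=\sum_i\eta_i(b)\eta_{\nu-i}(c)$. Hence, for monomials $w$ and $w'$,
\[
\Theta(bc)\equiv\Theta(b)\Theta(c)\pmod{ww'J^p[\tau]}\qquad(b\in w\Lambda',\ c\in w'\Lambda').\tag{1.5.2}
\]
In particular $\Theta$ induces a homomorphism of $A$-algebras $\Lambda'\to(\Lambda'/J^p)[\tau]$.

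Define $y$ by $\Theta(x)=x+y'$ and $\Theta(z_i)=z_i(1+y''_i)$. Its entries lie in $\tau J[\tau]$. Apply (1.5.2) to $t_j=\Theta(u_jz^{m_j})$ and divide by $z^{m_j}$. This gives
\[
u_j\equiv\Theta(u_j)\prod_i(1+y''_i)^{m_{ji}}\pmod{J^p[\tau]}.
\]
So $\Theta$ and translation by $y$ agree modulo $J^p$ on generators of $\Lambda$, hence on all of $\Lambda$.

If $F\in aJ$, then $\Theta(F)\in aJ[\tau]$. At $\tau=1$ the operator $\Theta$ equals $\prod_{\nu=1}^{p-1}(1-\eta/\nu)$, which maps $aJ$ into $aJ^p$ by (1.5.1). Therefore $\Theta(F)\in aJ^p+(1-\tau)aJ[\tau]$.
\end{pf}

We now pass to tubes. Fix a chart as in (1.3). Consider a topologically finitely generated $\cV$-algebra $Q$, an ideal $I_Q$ containing $\pi$, a $k$-homomorphism $A\to Q/I_Q$, and lifts $t_j\in Q$. Define $\Lambda_Q$ as in (1.2.1), with $Q$ in place of $A$, and let $P$ be the formal spectrum of its $\pi$-adic completion. Let $I_P$ be the kernel of $\Lambda_Q\to\cO(U)\otimes_AQ/I_Q$. Let $P^\circ\subset P_K$ be the open subset where the $t_j$ do not vanish and
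\[
\gamma:=|I_P|/|z|^\delta<1 .
\]

\begin{stat}{Theorem (1.6)}
There is an integer $M\ge0$, depending only on the chart and on $\delta$, with the following property. For all data as above there is $y\in(\tau\cO(P^\circ)[\tau])^N$ such that, on $P^\circ\times\{|\tau|\le1\}$, we have $|y|\le\gamma$ and the translation $\Phi_\tau$ by $y$ satisfies
\[
|I_P|\circ\Phi_\tau\ \le\ \max\Bigl(|1-\tau|\,|I_P|,\ \gamma^p,\ \frac{|I_Q|}{\langle|t|\rangle^M}\Bigr).
\]
In the complete intersection case one can take $M=0$.
\end{stat}

\begin{pf}
Put $a=z^\delta$. Let $F_1,\dots,F_s$ generate $I$, and choose lifts $\widetilde F_h\in\Lambda_Q$. Then $I_P$ is generated by $I_Q$ and the $\widetilde F_h$.

\step{The general case} We first work over $A$. Let $\Lambda'\subset\Lambda[1/z]$ be the $\Lambda$-algebra generated by the $G_h=F_h/a$, and let $J=(G_1,\dots,G_s)$. Put $\eta=\theta/a$, with $\theta$ as in (1.3.1). It is a combination of the $\partial_\nu$ with coefficients in $J$, so $\eta\Lambda\subset J$ and $\eta z_i\in z_iJ$. Moreover
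\[
\eta G_h=\frac{\theta F_h}{a^2}-G_h\frac{\eta a}{a}\in G_h+J^2 .
\]
So (1.5) applies. It gives $y$, which we write as polynomials in $G$ and $\tau$ with coefficients in $\Lambda$, divisible by $\tau$ and of order at least $1$ in $G$. For some integer $\nu$, large enough to clear the denominators of the $F_h^y$, it also gives identities
\[
\prod_i(1+y''_i)^\nu\,F_h^y=(1-\tau)\,a\,B_h(G,\tau)+C_h(G,\tau)\tag{1.6.1}
\]
in $\Lambda[1/z][\tau]$. Here $B_h$ and $C_h$ are polynomials with coefficients in $\Lambda$, of order at least $1$ and $p$ in $G$ respectively. After multiplication by a fixed power $(z_1\cdots z_l)^{M_0}$, these become identities in $\Lambda[\tau]$.

Now map all coefficients to $\Lambda_Q/I_Q\Lambda_Q$, lift them to $\Lambda_Q$, and replace $G_h$ by $\widetilde F_h/a$. Then (1.6.1) holds for $\widetilde F_h$ up to an element of $(z_1\cdots z_l)^{-M_0}I_Q\Lambda_Q[\tau]$. On $P^\circ$ we have $|\widetilde F_h/a|\le\gamma$, so $|y|\le\gamma$ and $|1+y''_i|=1$. Since $f$ is vertical, $|z_i|\ge\langle|t|\rangle$. The estimate follows with $M=lM_0$.

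\step{The complete intersection case} Here we work over $Q$ from the start. Let the $F_h$ be a basis of $I/I^2$. The matrix of $\psi$ gives $\Lambda_Q$-linear combinations $\xi_1,\dots,\xi_s$ of the $\partial_\nu$ such that the matrix $H=(\xi_g\widetilde F_h/a)_{g,h}$ is the identity plus a matrix with entries in $I_P/a$. Thus $|\det H|=1$ on $P^\circ$.

Let $\Lambda'\subset\cO(P^\circ)$ be generated over $\Lambda_Q$ by $I_P/a$ and $(\det H)^{-1}$. Its elements are bounded by $1$. Let $J$ be generated by the $G_h=\widetilde F_h/a$, and put
\[
\eta=\sum_{g,h}G_g(H^{-1})_{gh}\,\xi_h .
\]
Then $\eta\widetilde F_h=\widetilde F_h$, so $\eta G_h=G_h-G_h\,\eta a/a\in G_h+J^2$. For $c\in I_Q$ we have $\eta(c/a)=-(c/a)\,\eta a/a\in J$. The hypotheses of (1.5) therefore hold over $Q$. The lemma gives $|\widetilde F_h^y|\le\max(|1-\tau|\,|I_P|,\gamma^p)$, with no error term.
\end{pf}

\section*{2. Generalities on radii of overconvergence}

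\head{2.1.} A \emph{thickening} of a log pair $(\oX,D)$ consists of a formal scheme $\cP$, a closed $k$-subscheme $\oY$ with ideal $I_\cP$, a morphism $g:\oY\to\oX$, and divisors $\cD_i$ on $\cP$ with isomorphisms $\cD_i|_{\oY}\simeq g^*D_i$. It has an underlying frame $(g^{-1}X,\oY,\cP)$. If $z_i$ is a local equation of $\cD_i$, the function $|z_i|$ is well defined on $\cP_K$.

A morphism $h:\cP'\to\cP$ of thickenings maps $\oY'$ to $\oY$ over $\oX$, and comes with isomorphisms $h^*\cD_i\simeq\cD'_i$ extending the given ones on $\oY'$. It preserves the $|z_i|$, and $|I_\cP|\circ h\le|I_{\cP'}|$.

Thickenings have products. The product $\cP\times\cP'$ lies over the ordinary product and classifies isomorphisms between the two families of divisors. Locally it is given by $z'_i=w_iz_i$ with $w_i$ invertible. Its closed subscheme is $\oY\times_{\oX}\oY'$. Where the $z_i$ do not vanish, its generic fibre is open in $\cP_K\times\cP'_K$.

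A \emph{radius function} is a continuous function $R:(0,1]^l\to[0,1]$ with $R(1,\dots,1)=1$. Put
\[
W_\cP(R)=\{\,z_1\cdots z_l\ne0,\ \ |I_\cP|<R(|z|)\,\}\subset\cP_K .
\]
Morphisms of thickenings respect these sets. By [B 2, (1.2.2)], an admissible open of the tube of $\oY$ is a strict neighbourhood exactly when, for each $s<1$, it contains $\{|I_\cP|\le s,\ \langle|z|\rangle\ge\lambda\}$ for some $\lambda<1$. So $W_\cP(R)$ is a strict neighbourhood.

\begin{stat}{Definition (2.2)}
A \emph{crystal of radius $R$} is a family of coherent modules $\cE_\cP$ on the $W_\cP(R)$, with transitive isomorphisms $h^*\cE_\cP\simeq\cE_{\cP'}$. An overconvergent isocrystal $E$ on $(X,\oX)/K$ \emph{has radius $R$} if there is such a crystal with functorial isomorphisms $j^\dagger\cE_\cP\simeq E_\cP$. For $b\in\mathbb R_{\ge0}^l$, we say that $E$ \emph{has slopes $\le b$} if it has a radius equal to $\rho^b$ near $(1,\dots,1)$.
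\end{stat}

A radius is a lower bound: if $E$ has radius $R$, it has every smaller radius. The constant isocrystal has radius $1$. Restricting the isomorphism between the two inverse images on $\cP\times\cP$ to the infinitesimal neighbourhoods of the diagonal gives $\cE_\cP$ an integrable connection. All the transition isomorphisms are horizontal.

\head{2.3.} Call a morphism $\cP'\to\cP$ of thickenings a \emph{neighbourhood} if it is \'etale and identifies $\oY'$ with an open subset of $\oY$. It then identifies the corresponding tubes and the functions $|I|$ on them [B 2, (1.3.1)]. An \emph{atlas} is a finite family of thickenings $\cA_\alpha$ such that the closed subscheme of every thickening is covered by neighbourhoods which map to some $\cA_\alpha$. We use two kinds.

A \emph{standard atlas} comes from a finite affine covering of $\oX$ and closed embeddings $(x,z):U_\alpha\to\widehat{\mathbb A}^{n+l}$. A thickening maps to it locally, by lifting $x$ and the trivializations.

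If the log pair is smooth, we may also take affine formal lifts of opens of $\oX$, \'etale over affine space as in (1.1). To map a thickening $\cP$ to such a lift, we lift the coordinates to $\cP$ and form the fibre product over affine space. This fibre product is a neighbourhood.

On such a lift, $E$ comes from a vector bundle with connection on $\{|z_i|\ge\lambda\text{ for all }i\}$. Its Taylor series is a power series in the coordinates $y=(x'-x,\ z'/z-1)$ on the tube of the diagonal. Let $\beta_i(E)$ be the least $\beta\ge0$ such that, on each lift and for $\rho$ close to $1$, this series converges for $|y|<\rho^\beta$ over the affinoid $\{|z_i|=\rho,\ |z_j|=1\text{ for }j\ne i\}$. This number exists. It is the largest $p$-adic slope, or highest break, of $E$ along the components of $D_i$; see [C-M] for curves and [Ke 2, \S2] in general.

\begin{stat}{Proposition (2.4)}
Let $E$ be an overconvergent isocrystal on $(X,\oX)/K$.
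\begin{enumerate}
\item[(1)] Let $(\cA_\alpha)$ be an atlas. Suppose that the realizations $E_{\cA_\alpha}$ come from coherent modules on the $W_{\cA_\alpha}(R)$. Suppose that their gluing isomorphisms come from isomorphisms on the $W_{\cA_\alpha\times\cA_{\alpha'}}(R)$ which satisfy the cocycle condition. Then $E$ has radius $R$.
\item[(2)] $E$ has radius $R$ for some radius function $R$.
\item[(3)] If $(\oX,D)$ is smooth, then $E$ has slopes $\le b$ if and only if $\beta_i(E)\le b_i$ for all $i$.
\end{enumerate}
\end{stat}

\begin{pf}
\textbf{For (1).} Define $\cE_\cP$ locally as the inverse image under a morphism to some $\cA_\alpha$. Two such morphisms give, on a common neighbourhood, a morphism to $\cA_\alpha\times\cA_{\alpha'}$, and hence an isomorphism between the two inverse images. The cocycle condition lets us glue, and makes the result functorial.

\textbf{For (2).} Take a standard atlas. Coherent $j^\dagger\cO$-modules and their morphisms are germs of coherent modules and morphisms on strict neighbourhoods [B 2, (2.1.10)]. So the data in (1) exist, and satisfy the cocycle condition, on strict neighbourhoods in finitely many thickenings. Choose $s_n$ and $\lambda_n$ strictly increasing to $1$ such that these neighbourhoods contain $\{|I|\le s_n,\ \langle|z|\rangle\ge\lambda_n\}$. Take $R(\rho)=\varphi(\langle\rho\rangle)$, where $\varphi$ is continuous, vanishes on $(0,\lambda_1]$, is at most $s_n$ on $[\lambda_n,\lambda_{n+1}]$, and equals $1$ at $1$.

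\textbf{For (3).} The condition is clearly necessary. The converse is a convexity argument of the kind used in [Ke 3]. On a lift as in (2.3), let $g$ be a function on $\{|z_i|\ge\lambda\}$, and let $\|g\|_\rho$ be its supremum on $\{|z|=\rho\}$. By compactness this is upper semicontinuous in $\rho$. We claim that
\[
\|g\|_\rho\le\prod_\nu\|g\|_{\sigma_\nu}^{c_\nu}\qquad\text{if }\ \rho=\prod_\nu\sigma_\nu^{c_\nu}\ \text{coordinatewise},\ \ c_\nu>0,\ \ \sum c_\nu=1.\tag{2.4.1}
\]
Take a point with $|z|=\rho$ and extend scalars to make it rational. Its residue class contains a polyannulus through it, on which the $z_i$ with $\rho_i<1$ range over $\lambda\le|z_i|<1$ and the other coordinates are constant. Write $g=\sum g_\mu z^\mu$ there. Then $|g_\mu|\sigma^\mu\le\|g\|_\sigma$ for every radius $\sigma$ of the polyannulus. By semicontinuity the same holds for limits of such radii, and these include the $\sigma_\nu$. This proves (2.4.1).

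Write the vector bundle as a direct summand of a free module, and apply (2.4.1) to the Taylor coefficients of a finite set of generators. If $\langle\rho\rangle$ is close to $1$, then $\rho$ is a weighted geometric mean of the points $(1,\dots,\langle\rho\rangle,\dots,1)$. So the Taylor series converges for $|y|<\rho^b$ over $\{|z|=\rho\}$. By (2.4.1) again, the supremum over a box of radii is attained at a vertex. Hence the series converges on the open set $\{\langle|z|\rangle>\lambda',\ |y|<|z|^b\}$ for some $\lambda'<1$.

Any two lifts are locally isomorphic. After increasing $\lambda'$, the corresponding vector bundles with connection are isomorphic over $\{\langle|z|\rangle>\lambda'\}$. Composing with the Taylor series gives the isomorphisms required in (1), for any $R\le\rho^b$ that vanishes when $\langle\rho\rangle\le\lambda'$. After a further increase of $\lambda'$, the cocycle condition holds near $y=0$, and hence everywhere by analytic continuation in $y$.
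\end{pf}

\section*{3. Direct images of isocrystals}

\head{3.0.} We fix the following data until the end of \S3.4.
\begin{itemize}
\item A proper vertical morphism $f:(\oX,D)\to(\oS,T)$ with $X\to S$ smooth, and a different $\delta$ for it.
\item A finite covering of $\oX$ by charts $U_\alpha$ as in (1.3), whose coordinates $x$ generate $\cO(U_\alpha)$ over $k$. We let $M$ be the largest of the integers given by (1.6), so that $M=0$ in the complete intersection case.
\item An overconvergent isocrystal $E$ on $(X,\oX)/K$ of radius $R$, with a crystal $\cE$ as in (2.2).
\item A radius function $R'$ on $(0,1]^e$ such that
\[
R'(\rho^m)\le\rho^\delta\min\bigl(R(\rho),\rho^{\delta/(p-1)}\bigr)\qquad\text{for all }\rho\in(0,1]^l.\tag{3.0.1}
\]
\end{itemize}
Such data exist for every $f$ and $E$. Indeed $\delta$ exists by (1.4) and $R$ by (2.4). For $R'(\sigma)$ one can take the minimum of the right-hand side of (3.0.1) over $[\langle\sigma\rangle,1]^l$.

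\subsection*{3.1. Tubes of fixed radius}

Let $\cQ$ be a thickening of $(\oS,T)$, with closed subscheme $\oY$. Put $Z=\oX\times_{\oS}\oY$ and $Z_\alpha=U_\alpha\times_{\oS}\oY$. Let $P_\alpha$ be the formal scheme over $\cQ\times\widehat{\mathbb A}^{n+l}$ that classifies isomorphisms between the lift of $T_j$ and $\sum_im_{ji}\operatorname{div}(z_i)$, for all $j$. It is a thickening of $(\oX,D)$ with closed subscheme $Z_\alpha$. Near each point of $Z_\alpha$ it is the formal scheme $P$ of (1.6).

From now on, products of these thickenings are taken \emph{over $\cQ$}. This means that we use the fibre product over $\cQ$, and require the isomorphisms of divisors in (2.1) to be compatible with those just introduced. Multiplying by $P_\alpha$ then adds free coordinates $v$, namely the $x$ of the chart $U_\alpha$ and the $l$ invertible coordinates $w_i$.

Let $\cC$ be the category of open formal subschemes of finite products of the $P_\alpha$, with the morphisms over $\cQ$ that respect all these structures. The closed subscheme $Z_P$ of $P\in\cC$ is open in $Z$. Lifting functions from $Z_P$ to $P$ shows the following.

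\head{(3.1.1)} \textit{Near each point of $Z_P\cap Z_\alpha$, the projection $P\times P_\alpha\to P$ has a section $v=h$, and $I_{P\times P_\alpha}$ is generated by $I_P$ and the entries of $v-h$.}

\medskip
Let $P_\bullet$ be the \v Cech nerve of $\coprod P_\alpha$. In degree $n$ it is the disjoint union of all the products $P_{\alpha_0}\times\dots\times P_{\alpha_n}$, with repetitions allowed.

Suppose now that $\cQ=\Spf Q$ is affine and that the $t_j$ do not vanish on $V=\cQ_K$. We then call $V$ an \emph{affinoid base}. An affinoid open of an affine thickening on which the $t_j$ do not vanish becomes an affinoid base once we choose a model. The complexes below do not depend on this choice. Put
\[
r_-=\max_V\frac{|I_\cQ|}{\langle|t|\rangle^M},\qquad r_+=\min_VR'(|t|).
\]
We call the open interval $(r_-,r_+)$ the \emph{window} of $V$. It may be empty. On $P_K$ we have $|t|=|z|^m$. So for $s<r_+$, condition (3.0.1) gives
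\[
\frac s{|z|^\delta}<R(|z|),\qquad\Bigl(\frac s{|z|^\delta}\Bigr)^p\le s\Bigl(\frac s{r_+}\Bigr)^{p-1}.\tag{3.1.2}
\]
In particular the closed tube $P[s]=\{|I_P|\le s\}$ lies in $W_P(R)$. It is open in a polydisc over $V$. The inverse image of an affine open of $Z_P$ under the specialization map $\mathrm{sp}:P[s]\to Z_P$ is affinoid. Put
\[
\DR_P(s)=\mathrm{sp}_*\bigl(\cE_P\otimes\Omega^\bullet_{P[s]/V}\bigr),\qquad C(V,s)=\operatorname{Tot}\Gamma\bigl(\DR_{P_\bullet}(s)\bigr).
\]
For a real number $r<r_+$, we write $\DR_P(r^+)$ and $C(V,r^+)$ for the direct limits over $s>r$. The terms of $\DR_P(s)$ and of $\DR_P(r^+)$ have no higher cohomology on affine opens.

\begin{stat}{Proposition (3.1.3)}
If $r\le r'$ lie in the window of $V$, then $C(V,r'^+)\to C(V,r^+)$ is a quasi-isomorphism.
\end{stat}

\begin{pf}
The schemes $Z_P$ occurring in $P_\bullet$ are affine. So it suffices to show that each restriction $\DR_P(r'^+)\to\DR_P(r^+)$ is a quasi-isomorphism of complexes of sheaves. This is local on $Z_P$.

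\step{Step 1: homotopies} Let $\Phi_\tau$ be a translation of the coordinates of $P$ by functions $y$ that are polynomial in $\tau$ and divisible by $\tau$. Suppose that for $|\tau|\le1$ it preserves $P[s]$ and satisfies $|y|<R(|z|)$ there. Let $s<s'<r_+$. By compactness, for some $\varepsilon>0$ it defines a map
\[
\Phi:P[s]\times\{|\tau|\le1+\varepsilon\}\to P[s'],
\]
still with $|y|<R(|z|)$. The ideal of $P\times P$ is generated by $I_P$ and the coordinates that measure the displacement. So $(\mathrm{pr},\Phi)$ takes values in $W_{P\times P}(R)$. The crystal therefore gives a horizontal isomorphism $\Phi^*\cE_P\simeq\mathrm{pr}^*\cE_P$, equal to the identity at $\tau=0$.

Integration in $\tau$ from $0$ to $1$ converges because $\varepsilon>0$. It gives a homotopy between the restriction map and $\Phi_1^*:\DR_P(s')\to\DR_P(s)$. These are morphisms of sheaves on $Z_P$, since $|y|<1$ implies that $\Phi$ commutes with specialization.

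\step{Step 2: the case $P=P_\alpha$} Take $\Phi_\tau$ from (1.6). By (3.1.2), Step 1 applies to it for every $s$ in the window. Moreover $\Phi_1$ maps $P[s]$ into the tube of radius $\max(r_-,s(s/r_+)^{p-1})$.

If $r>r'(r'/r_+)^{p-1}$, then $\Phi_1^*$ defines a map $\DR_P(r^+)\to\DR_P(r'^+)$. By Step 1 it is a homotopy inverse of the restriction. Any two radii in the window are joined by finitely many such steps.

\step{Step 3: products} Let $P=P_{\alpha_0}\times\dots\times P_{\alpha_n}$. By (3.1.1), $P[s]$ is locally the product of $P_{\alpha_0}[s]$ with a polydisc $|v-h|\le s$. Apply Step 1 to $v\mapsto v-\tau(v-h)$. It shows that $\DR_{P_{\alpha_0}}(r^+)|_{Z_P}\to\DR_P(r^+)$ is a quasi-isomorphism, and likewise for $r'$. We conclude by Step 2.
\end{pf}

When the window is nonempty, we write $H^q(V)$ for $H^q(C(V,r^+))$, with any $r$ in the window.

\subsection*{3.2. Finiteness}

A \emph{system} on $\cC$ assigns to each $P$ a sheaf $\cF_P$ on $Z_P$ with no higher cohomology on affine opens. We require it to be contravariant in $P$ and compatible with restriction to opens. Taking direct images to $Z$, we obtain a complex of sheaves $\cF(P_\bullet)$ on $Z$. Its terms have no higher cohomology on $Z$.

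\begin{stat}{Lemma (3.2.1)}
Over $Z_\alpha$, both $\cF(P_\bullet)$ and $\cF(P_\alpha^{\bullet+1})$ map quasi-isomorphically to the total complex of $\cF(P_\alpha^{\bullet+1}\times P_\bullet)$.
\end{stat}

\begin{pf}
The \v Cech complex of a morphism with a section is a resolution. The projection $\coprod_{\alpha'}P_\alpha^{i+1}\times P_{\alpha'}\to P_\alpha^{i+1}$ has a section, and this gives the second quasi-isomorphism.

Let $P$ be a component of $P_\bullet$. By (3.1.1), $\cF_P\to\cF(P_\alpha^{\bullet+1}\times P)$ is a resolution on $Z_\alpha\cap Z_P$. Its terms are acyclic for the affine morphism $Z_\alpha\cap Z_P\to Z_\alpha$, so it remains a resolution after direct image. This gives the first.
\end{pf}

\begin{stat}{Lemma (3.2.2)}
The projection of $C(V,s)$ onto $\check C(s)=\Gamma(P_\bullet[s],\cE)$ is a quasi-isomorphism.
\end{stat}

\begin{pf}
We follow [B-dJ, \S2]. For $i>0$ we must show that the system $\mathrm{sp}_*(\cE\otimes\Omega^i)$ has an exact complex on $P_\bullet$. By (3.2.1) we may use $P_\alpha^{\bullet+1}$ instead. There the forms $dx$ and $dz/z$ of the various factors are a basis of $\Omega^1$. So our cosimplicial sheaf is the termwise tensor product of $\mathrm{sp}_*\cE$ with $\bigwedge^i(\mathbb Z^N\otimes\mathbb Z^{\bullet+1})$. The cosimplicial group $\mathbb Z^{\bullet+1}$ is homotopy equivalent to zero, because its normalized complex is $\mathbb Z\xrightarrow{\sim}\mathbb Z$. Termwise functors preserve cosimplicial homotopies, and the lemma follows.
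\end{pf}

\begin{stat}{Proposition (3.2.3)}
If the window of $V$ is nonempty, then $H^q(V)$ is a finite $\cO(V)$-module.
\end{stat}

\begin{pf}
Choose $r<s_1<s_2<s_3$ in the window, and integers $\mu,\nu\ge1$ with $s_3^\mu=|\pi|^\nu$.

\step{Step 1: a functorial lattice} For $P\in\cC$, let $\fT_P$ be the formal model of $P[s_3]$ given by the $\pi$-adic completion of the subring $\cO_P[\pi^{-\nu}I_P^\mu]$ of $\cO_P[1/\pi]$. Let $\mathcal J$ be its ideal generated by $I_P$ and $\pi^{-\nu}I_P^\mu$. Both are functorial in $P$. The subscheme defined by $\mathcal J$ is a closed subscheme of $Z_P$. The generators of $\mathcal J$ have spectral norm less than $1$ on $P[s_2]$.

Choose a coherent lattice $\cL^0_\alpha\subset\cE_{P_\alpha}$ on each $\fT_{P_\alpha}$. Let $\cL_P\subset\cE_P$ be the sheaf of sections whose inverse image on $\fT_{P\times P_\alpha}$ lies, for every $\alpha$, in the lattice $\cL_{P,\alpha}$ generated by $\cL^0_\alpha$. This is functorial in $P$.

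We check that $\cL_P$ is a coherent lattice. Locally there is a morphism $h:P\to P_\alpha$, and $\cL_P$ is contained in the lattice $\mathcal N$ generated by $h^*\cL^0_\alpha$. By quasi-compactness $\cL_P$ contains $\pi^n\mathcal N$ for some $n$. Then $\cL_P/\pi^n\mathcal N$ is the kernel of
\[
\mathcal N/\pi^n\mathcal N\longrightarrow\bigoplus_{\alpha'}\mathrm{pr}_{1*}\bigl(\pi^{-n}\cL_{P,\alpha'}/\cL_{P,\alpha'}\bigr).
\]
This is a map from a coherent sheaf to a quasi-coherent sheaf on a noetherian scheme, so its kernel is coherent.

\step{Step 2: use of properness} Put $L^\bullet=\Gamma(\fT_{P_\bullet},\cL)$. It is a complex of $Q$-modules with $L^\bullet[1/\pi]=\check C(s_3)$. For each $i$, the sheaves $\mathcal J^i\cL_P/\mathcal J^{i+1}\cL_P$ are coherent on $Z_P$. They form a system with $\cO_Z$-linear transition maps. On $P_\alpha^{\bullet+1}$ this system gives a complex of coherent sheaves on $Z_\alpha$. By (3.2.1), its complex on $P_\bullet$ therefore has coherent cohomology sheaves.

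The hypercohomology of that complex is the cohomology of $\mathcal J^iL^\bullet/\mathcal J^{i+1}L^\bullet$. It is finite over $Q$ in each degree, because $Z$ is proper over $\Spec Q/I_\cQ$. Hence $H^q(L^\bullet/\mathcal J^iL^\bullet)$ is a finite $Q$-module for all $i$ and $q$.

\step{Step 3: successive approximation} Fix Banach norms on the terms of $\check C(s_1)$ and $\check C(s_2)$. Let $c\in\check C^q(s_2)$ be a cocycle. By (3.1.3) and (3.2.2), there are a cocycle $c'\in\check C^q(s_3)$ and a cochain $b\in\check C^{q-1}(s_1)$ with $c=c'+db$ in $\check C^q(s_1)$. Such triples $(c,c',b)$ form a Banach space. By the open mapping theorem there is an $n$ such that, whenever $\|c\|\le1$, we can arrange that $\pi^nc'\in L^q$ and $\|\pi^nb\|\le1$.

Choose $i$ so large that the elements of $\mathcal J^iL^q$ have norm at most $|\pi|^{n+1}$ in $\check C^q(s_2)$. By Step 2, the image of $H^q(L^\bullet)$ in $H^q(L^\bullet/\mathcal J^iL^\bullet)$ is generated by finitely many cocycles $c_1,\dots,c_g\in L^q$. So
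\[
\pi^nc'=\sum a_hc_h+db'+c''\qquad\text{with }a_h\in Q,\ b'\in L^{q-1},\ c''\in\mathcal J^iL^q .
\]
In $\check C^q(s_1)$ we obtain
\[
c=\pi^{-n}\Bigl(\sum a_hc_h+d(b'+\pi^nb)\Bigr)+\pi c^{(1)},
\]
where $c^{(1)}=\pi^{-n-1}c''$ is again a cocycle of norm at most $1$ in $\check C^q(s_2)$. Repeat with $c^{(1)}$ and sum the resulting series. This writes $c$, in $\check C^q(s_1)$, as an $\cO(V)$-linear combination of the $c_h$ plus a coboundary. Every class in $H^q(V)$ is represented in $\check C^q(s_2)$, so the $c_h$ generate $H^q(V)$.
\end{pf}

\subsection*{3.3. Base change}

\begin{stat}{Proposition (3.3.1)}
Let $V=\cQ_K$ be an affinoid base which is smooth over $K$, and let $r$ lie in its window. Then the $H^q(V)$ are finite projective. Let $\cQ'\to\cQ$ be a morphism of thickenings such that $V'=\cQ'_K$ is an affinoid base with $|I_{\cQ'}|\le r$. Then
\[
H^q(V)\otimes_{\cO(V)}\cO(V')\xrightarrow{\ \sim\ }H^q(C(V',r^+)).
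\]
\end{stat}

We do not require $r$ to lie in the window of $V'$. This matters for (3.4.2.3).

\medskip
\begin{pf}
The $P[s]$ are smooth over $K$, and the $\cE_P$ carry compatible integrable connections over $K$. So the $\cE_P$ are locally free. The Katz--Oda filtration [K-O] of the absolute de Rham complex gives $H^q(V)$ a connection. A finite module with connection on a smooth affinoid of characteristic $0$ is projective.

Choose $r'>r$ in the window. Every class in $H^q(V)$ is represented in $C(V,r')$. By projectivity there is a linear map of complexes $\bigoplus_qH^q(V)[-q]\to C(V,r')$ that induces the identity on the cohomology of $C(V,r^+)$. For $r<s\le r'$, let $B(s)$ be the cone of the induced map to $C(V,s)$. By (3.1.3), $B(s^+)$ is acyclic for $s<r'$. Hence $B(s')\to B(s)$ is zero on cohomology for $s<s'\le r'$. By the open mapping theorem, in each degree a cocycle of $B(s')$ has a primitive in $B(s)$ whose norm is at most a fixed multiple of its own.

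Write $\cO(V')$ as a quotient of $O=\cO(V)\langle Y_1,\dots,Y_n\rangle$. Applying the last assertion to each coefficient shows that $\varinjlim_{s>r}B(s)\langle Y_1,\dots,Y_n\rangle$ is acyclic. Its terms are flat over $O$. The ring $O$ is regular of finite dimension, so $\cO(V')$ has a finite projective resolution over it. The complex therefore stays acyclic after tensoring over $O$ with $\cO(V')$.

Let $P'$ be the base change of $P$ to $\cQ'$. Its ideal is generated by $I_P$ and $I_{\cQ'}$. Since $|I_{\cQ'}|\le r$, we have
\[
P'[s]=P[s]\times_VV'\qquad\text{for }s>r .
\]
So the acyclic complex just obtained is the cone of $\bigoplus_qH^q(V)\otimes\cO(V')[-q]\to C(V',r^+)$.
\end{pf}

Fix a standard atlas of $(\oS,T)$. Call an affinoid base $V$ \emph{small} if it maps, as a thickening, to an affinoid base $V_1$ which is open in a member of this atlas and whose window meets that of $V$. Then $H^q(V)=H^q(V_1)\otimes\cO(V)$ by (3.3.1). Put
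\[
R''(\sigma)=\langle\sigma\rangle^MR'(\sigma).
\]

\begin{stat}{Corollary (3.3.2)}
There is a locally free crystal $\cH^q$ of radius $R''$ on $(\oS,T)$ whose sections over a small affinoid open $V$ are $H^q(V)$.
\end{stat}

\begin{pf}
We work locally on a thickening $\cQ$, so we may assume that it is affine and maps to a member $\cA$ of the atlas. At a point of $W_\cQ(R'')$ choose $r$ with $|I_\cQ|/\langle|t|\rangle^M<r<R'(|t|)$. The same inequalities hold at the image of this point under any morphism of thickenings, and they persist on affinoid neighbourhoods. So the small affinoids form an admissible covering of $W_\cQ(R'')$.

An affinoid subdomain of a small affinoid is small, with the same $V_1$. Hence $V\mapsto H^q(V)$ defines a locally free sheaf $\cH^q_\cQ$, and this sheaf is the inverse image of $\cH^q_\cA$. Given $h:\cQ'\to\cQ$, choose $r$ at a point of the source. The functoriality of $C(V,r^+)$ gives a map $h^*\cH^q_\cQ\to\cH^q_{\cQ'}$, which is independent of $r$ and transitive. It is an isomorphism, because both sides are the inverse image of $\cH^q_\cA$.
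\end{pf}

\subsection*{3.4. The radius of the direct images}

Let $(Y,\oY,\cQ)$ be a frame over $(S,\oS)$, and put $X_Y=X\times_SY$. The relative rigid cohomology $R^qf_{\rig*}(X_Y/\cQ;E)$ is a sheaf on $]\oY[_\cQ$, defined as follows [C-T, \S10]. Cover $Z$ by finitely many opens, and embed them as closed subschemes in formal schemes that are smooth over $\cQ$ near $X_Y$. Form the \v Cech nerve over $\cQ$. Then take the $q$-th derived direct image of the relative de Rham complex of $E$ on the tubes. The result is independent of the choices and functorial in the frame.

\begin{stat}{Proposition (3.4.1)}
Let $\cQ$ be a thickening of $(\oS,T)$, and let $Y\subset\oY$ be an open subset lying over $S$. There is an isomorphism, functorial in $(Y,\cQ)$,
\[
R^qf_{\rig*}(X_Y/\cQ;E)\simeq j_Y^\dagger\cH^q_\cQ .
\]
\end{stat}

\begin{pf}
We use the embeddings $Z_\alpha\subset P_\alpha$. The map from $P_\bullet$ to the ordinary \v Cech nerve is the identity on the closed subschemes, and is an isomorphism where the $t_j$ are invertible. By the strong fibration theorem [B 2, (1.3.5)], such a map identifies cofinal systems of strict neighbourhoods. So we may compute with $P_\bullet$.

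We may assume that $\cQ$ is affine and maps to a member $\cA$ of the atlas. It suffices to compute, functorially, the cohomology above an affinoid $V_0\subset\,]\oY[_\cQ$. After a rational covering, we may assume that among fixed generators of the ideal of $\oY\setminus Y$ in $\cQ$ there is one, $g$, of largest absolute value throughout $V_0$. Put $V_\lambda=V_0\cap\{|g|\ge\lambda\}$.

Above $V_0$, the tube of $Z_P$ is the admissible increasing union of the affinoids $\{|I_P|\le s\}$ for $s<1$. On each of them, the inverse images of the $V_\lambda$ are cofinal among the traces of strict neighbourhoods, and cohomology commutes with direct limits. So the complex we want is
\[
R\varprojlim_{s\to1}\ \varinjlim_{\lambda\to1}\ C(V_\lambda,s).
\]

Let $s_0=\max_{V_0}|I_\cQ|<1$. As $\lambda\to1$, the $|t_j|$ tend to $1$ uniformly on $V_\lambda$. Hence any compact interval in $(s_0,1)$ lies in the window of $V_\lambda$ for $\lambda$ close to $1$. Moreover $V_\lambda$ is then small: take $V_1=\{|I_\cA|\le s_0,\ |t_j|\ge\lambda'\}$ with $\lambda'$ close to $1$.

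By (3.1.3), the transition maps between the complexes $\varinjlim_\lambda C(V_\lambda,r^+)$, for $s_0<r<1$, are quasi-isomorphisms. These complexes are interleaved with the complexes $\varinjlim_\lambda C(V_\lambda,s)$, so the two inverse systems have the same derived limit. Its $q$-th cohomology is therefore $\varinjlim_\lambda H^q(V_\lambda)=\Gamma(V_0,j_Y^\dagger\cH^q_\cQ)$.
\end{pf}

\begin{stat}{Theorem (3.4.2)}
Let $f:(\oX,D)\to(\oS,T)$ be a proper vertical morphism of log pairs, with $X\to S$ smooth and with different $\delta$. Let $E$ be an overconvergent isocrystal on $(X,\oX)/K$ of radius $R$. Let $R'$ be a radius function such that
\[
R'(\rho^m)\le\rho^\delta\min\bigl(R(\rho),\rho^{\delta/(p-1)}\bigr)\qquad\text{for all }\rho .
\]
Then the following hold for every $q\ge0$.
\begin{enumerate}
\item[(3.4.2.1)] The sheaves $R^qf_{\rig*}(X_Y/\cQ;E)$, for all frames over $(S,\oS)$, form an overconvergent isocrystal $R^qf_{\rig*}E$. Its formation commutes with every base change of pairs. It has radius $\langle\sigma\rangle^MR'(\sigma)$, where $M$ depends only on $f$ and $\delta$.
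\item[(3.4.2.2)] If $f$ is a complete intersection with different $\delta$, then $R^qf_{\rig*}E$ has radius $R'$.
\item[(3.4.2.3)] If $(\oS,T)$ is smooth, then $R^qf_{\rig*}E$ has a radius equal to $R'$ near $(1,\dots,1)$, whatever the singularities of $\oX$. More generally, let $(\oS,T)$ be arbitrary and let $g:(\oS',T')\to(\oS,T)$ be a morphism from a smooth log pair, with matrix of multiplicities $m'$. Then $g^*R^qf_{\rig*}E$ has a radius equal to $R'(\sigma^{m'})$ near $(1,\dots,1)$.
\end{enumerate}
\end{stat}

\begin{pf}
\textbf{For (3.4.2.1) and (3.4.2.2).} Every frame over $(S,\oS)$ is locally of the kind considered in (3.4.1), since we can lift the $t_j$. Pulling back these lifts turns a morphism of frames into a morphism of thickenings. So by (3.4.1) and (3.3.2), the relative cohomology sheaves are coherent and all the base change maps between them are isomorphisms. This says that they form an overconvergent isocrystal, compatibly with base change. The crystal $\cH^q$ shows that it has radius $R''$. In the complete intersection case $M=0$, so $R''=R'$.

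\textbf{For (3.4.2.3).} A thickening of $(\oS',T')$ gives one of $(\oS,T)$, with $|t|=|t'|^{m'}$. Choose a radius function $R_1(\sigma)\le R'(\sigma^{m'})$, with equality near $(1,\dots,1)$, that vanishes unless $|\pi|<R''(\sigma^{m'})$. Take an atlas of smooth lifts $\mathcal S_\nu$ of $(\oS',T')$. Their ideal is $(\pi)$, so $\cH^q_{\mathcal S_\nu}$ is defined on all of $W_{\mathcal S_\nu}(R_1)$.

Let $\cQ$ be a product, in the sense of (2.1), of two or three of the $\mathcal S_\nu$. At a point of $W_\cQ(R_1)$ we can choose $r$ with
\[
\max\Bigl(|I_\cQ|,\ \frac{|\pi|}{\langle|t|\rangle^M}\Bigr)<r<R'(|t|).
\]
Each projection of the point has a small affinoid neighbourhood $V_\nu$ whose window contains $r$. It is smooth over $K$. Choose an affinoid neighbourhood $V$ of the point that maps into these and on which $|I_\cQ|\le r$. By (3.3.1), the inverse images on $V$ of the $\cH^q_{\mathcal S_\nu}$ are all identified with the single module $H^q(C(V,r^+))$.

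The resulting isomorphisms between these inverse images are unchanged if we shrink $V$ or change $r$. So they glue over $W_\cQ(R_1)$. The triple products give the cocycle condition. Where $|I_\cQ|<R''(|t|)$ we can take $r$ in the window of $V$, so there they are the transition isomorphisms of $\cH^q$. We conclude by (3.4.1) and (2.4)(1).
\end{pf}

\begin{stat}{Corollary (3.4.3)}
In the situation of (3.4.2), suppose that $(\oS,T)$ is smooth or that $f$ is a complete intersection with different $\delta$. Suppose that $E$ has slopes $\le b$, and let $c\in\mathbb R_{\ge0}^e$ satisfy
\[
\sum_jc_jm_{ji}\ \ge\ \delta_i+\max\Bigl(b_i,\frac{\delta_i}{p-1}\Bigr)\qquad\text{for all }i.
\]
Then every $R^qf_{\rig*}E$ has slopes $\le c$. In particular, inequality (0.1) holds.
\end{stat}

\begin{pf}
Since $f$ is vertical, $\rho$ is close to $(1,\dots,1)$ whenever $\rho^m$ is. So we may take for $R'$ the function $\sigma^c$, multiplied by a cut-off function equal to $1$ near $(1,\dots,1)$. For (0.1), the cokernel in (1.4)(2) is locally the structure sheaf of the zero scheme of $f^*(dt/t)$. Hence $\delta$ is a different, and (2.4)(3) applies on both $\oX$ and $\oS$.
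\end{pf}

\noindent\textit{Remarks (3.4.4).}
\begin{enumerate}
\item[(i)] Assertion (3.4.2.2) holds on the whole range of radii, not only near the boundary. In the situation of (0.1), take $E$ constant and put $c=\frac p{p-1}\max_i\delta_i/m_i$. We can then take $R'(\sigma)=\sigma^c$. On any local smooth lift of $\oS$, the direct images extend to vector bundles with connection on $\{t\ne0,\ |t|^c>|\pi|\}$. Their Taylor series converge there for $|t'/t-1|<|t|^c$.
\item[(ii)] If $f$ is a logarithmically smooth morphism of smooth log pairs, then $\delta=0$ by (1.4)(2). The condition on $R'$ becomes $R'(\rho^m)\le R(\rho)$, so no radius is lost. In particular, if $E$ has slope $0$, so do its direct images.
\item[(iii)] For coherence and base change in (3.4.2.1), the boundary need not be a divisor. Locally write $S=\bigcup\{t_\nu\ne0\}$. Above an affinoid on which a lift of $t_\nu$ dominates lifts of the others, the functors $j^\dagger$ do not change when $S$ is replaced by $\{t_\nu\ne0\}$. One can then take $T=\operatorname{div}(t_\nu)$ and $D=f^*T$.
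\end{enumerate}

\subsection*{3.5. Optimality}

\begin{stat}{Proposition (3.5.1)}
Let $n$ and $\nu$ be positive integers prime to $p$. Let $b$ be zero or a positive integer prime to $p$, and let $0\le q\le2d$. There is a morphism $f$ as in (0.1), of relative dimension $d$, and an isocrystal $E$, with
\[
l=1,\qquad m_1=p\nu,\qquad\delta_1=(p-1)n,\qquad\beta_1(E)=b,
\]
for which (0.1) is an equality in degree $q$.
\end{stat}

The pairs $(\delta_1/m_1,\beta_1/m_1)$ so obtained are dense in $\mathbb R_{\ge0}^2$. Hence $\delta+\max(\beta,\delta/(p-1))$ is the smallest continuous function of the normalized different and slope that bounds the slope of the direct images.

\medskip
\begin{pf}
We use the theorem of Matsuda, Tsuzuki and Crew [Ke 1, Theorem 5.23]. For an isocrystal with finite monodromy on a curve over a perfect field, it says that the largest slope at a boundary point is the largest upper ramification break of the local Galois representation. The examples are defined over $\mathbb F_p$, and slopes do not change under extension of scalars.

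Take $\oS=\mathbb A^1$ with boundary $t=0$. Let $\oX$ be its normalization in the extension
\[
s^\nu=t,\qquad w^p-w=s^{-n}.
\]
This cover is \'etale over $\mathbb G_m$, and has a single point $D_1$ over $0$, of multiplicity $p\nu$. The Artin--Schreier step has different exponent $(p-1)(n+1)$. So $dt/t$ vanishes to order $(p-1)n$ as a logarithmic form.

If $b=0$, let $E$ be constant. Otherwise let $E$ be the direct image of the constant isocrystal under an Artin--Schreier cover of $X$ defined by a function with a pole of order $b$ at $D_1$.

The local extension at $D_1$ has largest upper break $n/\nu$. Its Herbrand function is $\varphi(x)=x/\nu$ for $x\le n$, and $\varphi(x)=(n+(x-n)/p)/\nu$ for $x\ge n$. The representation induced from one of largest break $b$ therefore has largest break
\[
\max\Bigl(\frac n\nu,\varphi(b)\Bigr)=\frac{(p-1)n+\max(b,n)}{p\nu}.
\]
This is the right-hand side of (0.1), which settles $d=0$.

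For $d>0$, multiply $\oX$ by the reduction of an abelian scheme of dimension $d$ over $\mathbb Z_p$. The $q$-th direct image is then a sum of $\binom{2d}q$ copies of the previous one.
\end{pf}

One might hope that (3.4.3) holds for all models over all bases. It does not.

\begin{stat}{Proposition (3.5.2)}
Let $p$ be odd. Put
\[
\oS=\Spec k[t,v,w]/(t(vw-t)),\qquad\oX=\Spec k[t,v,w,x]/(vw-t,\ x^2-v),
\]
with $T=\operatorname{div}(t)$ and $D=f^*T$. Then $f$ is finite, is \'etale over $S$, and has different $1$. But the direct image of the constant isocrystal does not have slope $\le c$ for any $c<2$, although $p/(p-1)<2$.
\end{stat}

\begin{pf}
In the chart $\Lambda=A[x,z,u^{\pm1}]/(t-uz)$ we have $I=(x^2-v,\ vw-t,\ u-1)$. The derivation
\[
\theta=\tfrac12wx(x^2-v)\,\partial_x-t(u-1)(z\partial_z-u\partial_u)
\]
satisfies (1.3.1) with $\delta=1$ on the three generators. Here we use that $z\equiv t\equiv wx^2$ modulo $I$, and that $t(vw-t)=0$.

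Suppose that the direct image has slope $\le c$; we may assume $1\le c<2$. Evaluate the corresponding crystal on the thickening $\widehat{\mathbb A}^3$. Fix a value $t_0$ of $t$ in a finite extension of $K$, with $|t_0|<1$ close to $1$. The fibre at $t_0$ of $\{|t(vw-t)|<|t|^c\}$ contains the open bidisc $|v|,|w|<|t_0|^{(c-1)/2}$. This bidisc contains the circle
\[
vw=t_0,\qquad|v|=|t_0|^{1/2}.
\]
On a closed bidisc of intermediate radius, the determinant of the crystal is a trivial line bundle. Its connection form is closed, hence exact on a smaller bidisc that still contains the circle. So in any basis, its connection form on the circle has residue in $\mathbb Z$.

On the other hand, consider the frame $\{vw=t\}\subset\widehat{\mathbb A}^3$. Over it $f$ lifts to the double cover $x^2=v$. So on a strict neighbourhood, the determinant of the direct image has connection form $dv/2v$. This strict neighbourhood contains our circle when $|t_0|$ is close to $1$. The residue is then $1/2$, a contradiction.
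\end{pf}

\end{document}
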